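# Tight lower bounds for Nash equilibria in anonymous games

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge2$, an inverse-polynomially accurate Nash equilibrium of an $n$-player anonymous game with $k$ actions can be found in time $n^{O(\log^{k-1}n)}$. We prove that time $n^{\log^{k-1-o(1)}n}$ is necessary under the Exponential Time Hypothesis for PPAD. In particular, under this hypothesis, two-action anonymous games have no fully polynomial-time approximation scheme (FPTAS). The best previous lower bound was $n^{\log^{1-o(1)}n}$, and it required at least three actions.

## 1. Introduction

In an *anonymous game*, $n$ players share $k$ actions. Each player has her own payoff table, with entries in $[0,1]$. Her payoff depends on her action and on how many other players choose each action. In an *$\varepsilon$-equilibrium*, nobody gains more than $\varepsilon$ by deviating. It is *well-supported* if every action played with positive probability is within $\varepsilon$ of a best response.

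End-of-Line, the defining problem of PPAD, gives circuits $S,P$ of total size $N$ with $P(0)=0\ne S(0)$. It asks for $x$ with $P(S(x))\neq x$ or $S(P(x))\ne x\ne0$. *ETH for PPAD* [1, 13] asserts that this requires time $2^{N/(\log N)^{O(1)}}$.

### Previous results

- Daskalakis and Papadimitriou [6, 7] gave polynomial-time approximation schemes for fixed $k$.
- Diakonikolas, Kane and Stewart [8, 9] compute well-supported $\varepsilon$-equilibria in time $\mathrm{poly}(n)\cdot\exp(O(\log^k(1/\varepsilon)))$. For $k\ge3$ they save a power of $\log\log(1/\varepsilon)$ in the exponent. See also [5].
- Cheng, Diakonikolas and Stewart [4] reach error $n^{-1+\gamma}$ in polynomial time for every fixed $\gamma>0$. They conjectured that smaller inverse-polynomial errors require quasi-polynomial time.
- Chen, Durfee and Orfanou [3] proved PPAD-completeness for seven actions at exponentially small error.
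- Liu [12] recently extended that result to two actions. He also proved that, with three actions, error $1/n$ requires time $n^{\log^{1-o(1)}n}$ under ETH for PPAD.

These results leave two questions. Is there an FPTAS for two actions? Must the power of the logarithm grow with $k$? We answer both.

### New results

**Theorem 1.** Fix $k\ge2$. There are a constant $c$ and a deterministic reduction from End-of-Line instances of size $N$ to $k$-action anonymous games with $n$ players, where
$$\log n\le N^{1/k}(\log N)^{O(1)}.$$
The game is built in time $\mathrm{poly}(n)$, and any $1/(n\log^c n)$-equilibrium yields a solution in polynomial time. For every fixed $\gamma>0$, the same statement holds for well-supported $n^{-\gamma}$-equilibria.

**Corollary 2.** Assume ETH for PPAD and fix $k\ge 2$. Both problems in Theorem 1 require time $\exp\big(\log^k n/(\log\log n)^{O(1)}\big)$. In particular, there is no FPTAS for two actions.

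At inverse-polynomial error, the bounds are now as follows.

| Actions | Previous lower bound | This paper | Upper bound [8, 9] |
|---|---|---|---|
| $2$ | no superpolynomial bound | $n^{\log^{1-o(1)}n}$ | $n^{O(\log n)}$ |
| $k\ge3$ | $n^{\log^{1-o(1)}n}$ [12] | $n^{\log^{k-1-o(1)}n}$ | $n^{O(\log^{k-1}n)}$ |

For equilibria that are not well-supported, our error is a polylogarithmic factor below Liu's $1/n$. By [4], it cannot be raised to $n^{-1+\gamma}$.

### The idea

Leung and Lui [11] showed that a function of the histogram of independent reports is nearly insensitive to any one report, because the other players' randomness hides it. This holds even if some players behave arbitrarily. They deduced privacy and approximate truthfulness. Similar smoothing underlies the algorithms above.

Every anonymous payoff is a function of a histogram, and our hardness proof involves a loosely similar hiding effect. Put $d=k-1$. We store about $m^d$ numbers, of about $m$ bits each, in the low-order moments of a population of *workers*. The workers rarely play a nonzero action, so they are hidden from high-order statistics of the histogram. Other players, the *anchors*, copy the stored numbers into those statistics. There a worker can read them with exponentially large gain and almost no interference. A further crowd of *fillers* generates Poisson noise that hides the players we cannot control. The construction stores $m^k$ bits at precision $m^{-O(m)}$, which explains the exponent.

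Section 3 builds a hard problem on $m^d$ real variables. Section 4 shows how to prescribe players' responses without spending an extra action. Section 5 combines the two.

We borrow several ideas. A player can infer her own probability from a pinned mean [6]. Players can be told apart by scale [3], and by evaluating a generating polynomial at a root [12]. Section 3 adapts the vector field of Hirsch, Papadimitriou and Vavasis [10], together with Rubinstein's local End-of-Line and four-segment embedding [13].

## 2. Notation

The actions are $0,1,\dots,d$. A mixed strategy is a vector $p\in\mathbb R_{\ge0}^d$ listing the probabilities of the nonzero actions. Its *mass* is $|p|=\sum_a p_a$. We write $x_+=\max(x,0)$, and $A=B\pm e$ for $|A-B|\le e$. The integer $m$ is always sufficiently large. Implied constants depend on $d$ and on constants already fixed. Auxiliary symbols are local to each section.

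For a power series $F=\sum_\alpha F_\alpha z^\alpha$ in $d$ variables, put
$$\|F\|_\rho=\sum_\alpha|F_\alpha|\rho^{|\alpha|},\qquad \|F\|=\|F\|_1 .$$
These norms are submultiplicative, and error terms for series refer to $\|\cdot\|$. The parts of total degree below $M$ and at least $M$ are $F_{<M}$ and $F_{\ge M}$. A *functional* $\ell(F)=\sum\ell_\alpha F_\alpha$ has *degree* $\max\{|\alpha|:\ell_\alpha\ne0\}$ and *norm* $\max|\ell_\alpha|$.

If $X$ counts the nonzero actions of independent players, then
$$\mathbb E\,(1+z)^X=\prod_j(1+\langle p_j,z\rangle),\qquad\text{where }(1+z)^X=\prod_a(1+z_a)^{X_a}.$$
We also use the centred factor $\psi_p=(1+\langle p,z\rangle)e^{-\langle p,z\rangle}$.

**Lemma 3 (hiding).** Let $F$ be a product of factors $(1+\langle p,z\rangle)^{\pm1}$ and $e^{\pm\langle p,z\rangle}$, whose vectors have total mass $w$, counted with multiplicity. If $\rho\ge1$ and $\rho w\le1/4$, then
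$$\|F-1\|_\rho\le4\rho w,\qquad \|F_{\ge M}\|\le\rho^{-M}\quad(M\ge1).$$

*Proof.* Each factor is within $2\rho|p|$ of $1$ in $\|\cdot\|_\rho$. So $\|F-1\|_\rho\le e^{2\rho w}-1\le4\rho w\le1$, which gives both claims. ∎

## 3. A hard problem with few real variables

A *$(D,m)$-system* consists of functions $f_1,\dots,f_D:\mathbb R^D\to[-1,1]$ such that each $f_j$:

- depends only on four specified coordinates;
- is $2^m$-Lipschitz and can be evaluated to any precision in polynomial time;
- equals $-\operatorname{sign}(y_j)$ whenever $|y_j|\ge1$.

A *solution* is a point $y$ with $|f_j(y)|\le1/2$ for all $j$.

**Proposition 4.** End-of-Line of size $N$ reduces in polynomial time to solving a $(D,m)$-system with $m\le N^{1/(d+1)}(\log N)^{O(1)}$ and $D=m^d-d-1$.

*Proof.* Here $\tilde O$ hides powers of $\log N$. Draw an edge $u\to v$ if $S(u)=v\ne u$ and $P(v)=u$. We may assume that an edge leaves $0$, since otherwise $0$ is a solution. An *end* is a nonzero vertex with exactly one incident edge. Every end is a solution.

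**Step 1: shallow circuits.** Take a circuit with $g=O(N)$ gates that computes the two neighbours of $u$ and whether they exist. Let $W(u)$ list its gate values in topological order.

Replace each edge $u\to v$ by a path of states $(u,w,v,w',j)$, for $j=0,\dots,2g$. Here $w$ is $W(u)$ with all but the first $\min(g,2g-j)$ bits set to zero, and $w'$ is $W(v)$ with all but the first $\min(g,j)$ bits set to zero. Join the last state of an edge to the first state of the next edge, if there is one. All other strings are isolated.

One of $w,w'$ is always complete. So validity of a state is a conjunction of $O(N)$ tests, each involving $O(1)$ bits and comparisons of $j$ with constants. A step either changes $j$ and one bit, or copies blocks. Hence the new successor and predecessor have circuits of size $\tilde O(N)$ and depth $\tilde O(1)$. They return their input when the neighbour does not exist. Relabel by an exclusive-or so that the source is $0$. Ends of the new graph give ends of the old graph.

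**Step 2: words.** Let $l=\Theta(N^{1/(d+1)})$ be a power of two. A *word gate* is an efficiently computable function of at most three reals, with values and Lipschitz constant bounded by $2^{O(l)}$. A circuit of word gates is *small* if it has size $\tilde O(N/l)$ and depth $\tilde O(1)$. Pack $l$ bits into an integer in $[0,2^l)$. An efficiently computable operation on three such words extends to a word gate by clamping and piecewise multilinear interpolation.

The circuits of Step 1 can be simulated on packed inputs by small circuits. To see this, make fan-in and fan-out at most two, and keep all wires in one array whose length is a power of two. The graph joining each wire to the gates it feeds is a union of two matchings. So two fixed permutations bring the inputs of every gate to that gate's position, and one round of word operations updates all gates. Repeat this once per level.

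By Beneš routing [2], a permutation of $2^j$ positions is a product of $2j-1$ stages. Each stage swaps some pairs of positions that differ in one fixed address bit. In a stage, each output word depends on at most two input words, which proves the claim.

We now regard the vertex set as $\mathcal V=\{0,\dots,2^l-1\}^q$, with $q=\tilde O(N/l)$.

**Step 3: a vector field.** Work in $\mathbb R^q\times\mathbb R^q\times\mathbb R\times\mathbb R$ with the Euclidean norm. Call the last coordinate the *height*, and let $e$ be its unit vector. Draw an edge $u\to v$ at height zero as
$$(u,u,0)\to(u,v,0)\to(u,v,1)\to(v,v,1)\to(v,v,0).$$
Add one more segment: the vertical ray above the origin, directed downwards. All segments have length at least $1$, and consecutive segments are orthogonal. Nonconsecutive segments are at distance at least $1$, because some coordinate is a different constant integer on the two.

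For a segment $s$, let $d_s$ be its unit direction and $x_s$ its point nearest to $x$. Put $h=1/100$ and
$$\delta_s=\max(h,|x-x_s|_2),\qquad\delta=\min_s\delta_s,\qquad w_s=\big(1-10(\delta_s-\delta)/h\big)_+,$$
$$\tau=\sum_sw_sd_s,\qquad \nu=\sum_sw_s(x_s-x).$$
Let $F_0(x)$ equal $\tau,\nu,-\tau,e$ when $\delta=h$, $\delta=2h$, $\delta=3h$, $\delta\ge4h$ respectively. Interpolate linearly in $\delta$ between these cases. Only segments within $5h$ of $x$ matter. There are at most two of them, and if there are two they are consecutive.

*Claim.* $|F_0(x)|_2$ is at least an absolute positive constant, unless $x$ is within $5h$ of $(u,u,0,0)$ for an end $u$.

This is clear for $\delta\ge4h$. It also holds for $\delta=h$ and for $3h\le\delta\le4h$, since there $|\tau|_2\ge1$ and $\langle\tau,e\rangle\le0$. So suppose $h<\delta\le3h$. If only one segment is within $5h$, then $x_s$ is interior to it. Hence $\nu\perp\tau$ and $|\nu|_2>h$, which suffices.

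Otherwise $x$ is within $10h$ of a corner. Choose coordinates in which the incoming segment lies on the negative $x_1$-axis and the outgoing segment on the positive $x_2$-axis. Let $x_\perp$ be the remaining component of $x$. Then $|F_0|_2$ is a continuous function of $(x_1,x_2,|x_\perp|_2)$, and it is the same function for every corner of every instance. By compactness, it suffices to show that $\tau$ and $\nu$ are linearly independent.

This is clear if $x_\perp\ne0$. If $x_\perp=0$, then
$$\det(\tau,\nu)=w_2^2x_1-w_1^2x_2+w_1w_2\big((x_1)_++(-x_2)_+\big).$$

- If $x_1<0<x_2$, the determinant is negative.
- If $x_2\le0\le x_1$, then $w_1=w_2=1$ and it is positive.
- If $x_1,x_2>0$, then $\delta=x_1$ and $w_2=1$. Moreover $w_1>0$ forces $|x|_2<1.1x_1$, and so $x_2<x_1$. The determinant is positive.
- The case $x_1,x_2<0$ is symmetric.

This proves the claim.

Let $x'$ be the horizontal part of $x$, and put $F(x)=F_0(x)-(\text{height}-1)_+\,x'$. Let $H(x)$ be $x+F(x)$ clamped to the box $[-1,2^l]^{2q+1}\times[-1,2]$. Suppose $x$ lies in this box and $|H(x)-x|_2$ is below a small enough absolute constant.

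At height at least $3/2$, the horizontal part of $F$ is $-\xi x'$ with $\xi\ge1/2$. This forces $|x'|_2\le h$, and then the vertical displacement is $-1$, a contradiction. So the height is below $3/2$. Next, $\delta<4h$, since otherwise the vertical displacement is at least $1/2$. Hence $x$ is at distance at least $1/2$ from the boundary, and $|F|_2$ is small. Finally $|F|_2\ge|F_0|_2$, because above height $1$ the horizontal part of $F_0$ is a nonpositive multiple of $x'$. By the claim, rounding $x$ gives an end.

The map $H$ has a small circuit. Round the first block of $x$ to $u$, using gates that are exact within distance $1/4$ of an integer. Compute the first two segments of the edge leaving $u$. Similarly, round the second block to $v$ and compute the last two segments of the edge entering $v$. With the ray, these five candidates include every segment that matters.

For each of the first four candidates, replace $\delta_s$ by the maximum of three numbers: $\delta_s$, the $\ell_\infty$-distance of the unrounded block from $\mathcal V$, and $1$ minus the $\ell_\infty$-length of the computed edge. This leaves $\delta_s$ unchanged when the rounding is exact and the edge exists. Otherwise it makes $\delta_s\ge1/4$, so the candidate is ignored. What remains is $O(1)$ vector operations, with sums and maxima computed by binary trees. Divisions and square roots need only be applied to numbers clamped below at $h^2$.

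**Step 4: the system.** Clamp the inputs to the box, and identify each input with the corresponding output gate. After rescaling by $2^{-O(l)}$, the gates become equations $y_j=g_j(y)$ with $|g_j|\le1/2$. Put $m=2l\lceil\log N\rceil^A$ for a large constant $A$, and let $f_j$ be $2^{m/2}(g_j(y)-y_j)$ clamped to $[-1,1]$.

A solution satisfies every gate equation to within $2^{-m/2}$. Errors grow by a factor $2^{O(l)}$ per level. So for large $A$ a solution gives an approximate fixed point of $H$, and hence an end. There are $\tilde O(l^d)\le m^d-d-1$ variables, and we pad with $g_j=0$. ∎

## 4. Prescribing responses

Fix an integer $C\ge1$ and put $\delta=m^{-Cm}$. Suppose we are given the following rational data:

- a number $\mu\in[m^{-C},1/m]$;
- a set $I$ of at most $m^C$ *anchors*, with *homes* $\bar p_i\ge0$ of total mass at most $1/m$;
- a set $J$ of at most $m^{Cm}$ *workers*, for which we put $\bar p_i=0$;
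- functionals $\ell_{i,a}$, for $i\in I\cup J$ and $1\le a\le d$, of degree at most $Cm$ and norm at most $m^{Cm}$. For anchors, the degree is at most $dm$ and the norm at most $m^{-4dm}$.

For strategies $(p_i)$, define
$$\Psi=\prod_{j\in I\cup J}\psi_{p_j},\qquad\Psi_i=\frac{\Psi}{1+\langle p_i,z\rangle},\qquad T_{i,a}=\bar p_{i,a}+\ell_{i,a}(\Psi_i).$$

**Proposition 5.** Let $n=m^{C'm}$, where $C'$ is any sufficiently large integer constant. In time polynomial in $n$ and the data, one can build an $n$-player anonymous game with $d+1$ actions, in which every $\mu/(10n)$-equilibrium efficiently yields strategies with these properties:

1. The anchors have total mass at most $2/m$ and satisfy $p_{i,a}=(T_{i,a})_+\pm\delta$.
2. The workers have total mass at most $2d\mu$ and satisfy $p_{i,a}\le(T_{i,a})_++\delta$.
3. If the workers have total mass at most $\mu/2$, they satisfy $p_{i,a}=(T_{i,a})_+\pm\delta$.

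The same holds for well-supported $n^{-\gamma}$-equilibria if $C'$ is large enough in terms of $\gamma$.

### The game

Set
$$\delta_0=m^{-10Cm},\qquad K_0=\delta_0^{-2},\qquad r=40Cm,\qquad\kappa=\frac{\mu}{20r},$$
$$\Gamma=K_0(400/\kappa^3)^{2r},\qquad\Lambda=\Gamma^3,\qquad\beta=1/\Lambda,\qquad\varepsilon=\Lambda^{-8}.$$
All these numbers and their reciprocals are at most $m^{O(m)}$. Put
$$c_a=\mu+\sum_{i\in I}\bar p_{i,a},\qquad t_a^*=2r(1-\kappa)+(1-\beta)+c_a .$$

For an integer $x\ge0$, let $\chi(x)$ be the sum of the coefficients of $u^0,\dots,u^r$ in $u^x/(\kappa+(1-\kappa)u)^{2r}$. Then $\chi(x)=0$ for $x>r$, and
$$|\chi(x)|\le\binom{3r}{r}\kappa^{-3r}\le(8/\kappa^3)^r.$$
With $\omega=-\beta/(1-\beta)$, define three *penalties*
$$\Pi_l(x)=\Lambda^{2l}\omega^x+K_0(\chi(x)-1),\qquad l=1,2,3.$$

Let
$$\Phi^*=\prod_a(1+(1-\kappa)z_a)^{2r}\,(1+(1-\beta)z_a)\,e^{c_az_a}.$$
For a count vector $x$, put $h_{i,a}(x)=\ell_{i,a}((1+z)^x/\Phi^*)$ if $|x|\le m^2$, and $h_{i,a}(x)=0$ otherwise. The coefficient of $z^\alpha$ in $(1+z)^x/\Phi^*$ is at most $(|x|+2r+2)^{|\alpha|}$ in absolute value. Hence
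$$|h_{i,a}|\le m^{4Cm}\ \text{ for workers},\qquad |h_{i,a}|\le m^{-dm}\ \text{ for anchors}.\tag{1}$$

The *core* players are the anchors, the workers, and four auxiliary groups for each action $a\ne0$. Action $0$ pays every core player $0$. An auxiliary player for $a$ gets $-1$ from any action other than $0$ and $a$. If $x$ counts the other players' actions, action $a$ pays as follows.

| Players | Payoff of action $a$ |
|---|---|
| $2r$ screen players | $x_a-t_a^*+1-\kappa$ |
| one mirror | $x_a-t_a^*+1-\beta$ |
| $2r+2$ reserves | $2^{2r+1-x_a}-1-\mu$ |
| $1/\delta_0$ fillers | $x_a-t_a^*+\Pi_3(x_a)$ |
| worker $i$ | $x_a-t_a^*+\Pi_2(x_a)+h_{i,a}(x)$ |
| anchor $i$ | $x_a-t_a^*+\Pi_1(x_a)+h_{i,a}(x)+\bar p_{i,a}$ |

There are $n_0=\Theta(1/\delta_0)$ core players. The other $n-n_0$ players are *bystanders*, who get $1$ from action $0$ and $0$ otherwise. Finally, cap each linear term $x_a$ at $2n_0$, and rescale the core payoffs affinely into $[0,1]$. The scaling factor is $m^{-O(m)}$ and does not depend on $C'$.

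### Proof of Proposition 5

Take an $\varepsilon'$-equilibrium with $\varepsilon'=\mu/(10n)$. Each bystander has mass at most $\delta_0$, and their total mass is at most $\mu/10$. So the cap changes expected payoffs by $O(1/n_0!)$, which is much less than $\varepsilon$.

A core player puts probability at most $\sqrt{\varepsilon'}$ on actions that are more than $\sqrt{\varepsilon'}$ worse than her best response. Move this probability to a best response. Afterwards, all her supported actions are within $(2n_0+1)\sqrt{\varepsilon'}$ of optimal.

For large $C'$ we may therefore assume that *the core players use only $\varepsilon$-best responses for the uncapped, unscaled payoffs in the table*. A well-supported $n^{-\gamma}$-equilibrium has this property directly, and its bystanders have mass zero.

In Steps 1–3, fix $a$ and drop it from the notation. Let $t$ be the total probability placed on $a$, and put $\sigma=t-t^*$. For player $i$, the term $x-t^*$ has expectation $\sigma-p_i$.

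Call the screen players and the mirror *heavy*, and everyone else *light*. Write $q_j=1-p_j$ for heavy players, with index $0$ for the mirror. Their best-response conditions give
$$q_j=\operatorname{clamp}_{[0,1]}(\kappa-\sigma)\pm\varepsilon\quad(j\neq0),\qquad q_0=\operatorname{clamp}_{[0,1]}(\beta-\sigma)\pm\varepsilon.\tag{2}$$
The total probability that light players place on $a$ is
$$w=\sigma+c+\sum_{j\ne0}(q_j-\kappa)+(q_0-\beta).\tag{3}$$

**Step 1: always $\sigma\ge-1/10$, and if $\sigma\le1/10$ then $w\le1/4$.**

For $0\le\sigma\le1/10$ this follows from (2) and (3). Suppose $\sigma<0$. Then $t<2r+2$, so some reserve plays $0$ with positive probability. Her best-response condition implies
$$2^{2r+1}\prod_{\text{all }j}(1-p_j/2)\le1+2\mu.$$
The function $\varphi(p)=-\log_2(1-p/2)$ has $\varphi(0)=0$, $\varphi(1)=1$ and $\varphi''\ge1/3$. So $\varphi(p)\le p-p(1-p)/6$, and
$$\frac16\sum_jp_j(1-p_j)\le t-(2r+1)+3\mu\le\sigma+c+3\mu.$$
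Thus $|\sigma|=O(1/m)$. By (2), every heavy player has $q_j\le1/2$, so $\sum q_j\le2\sum p_jq_j=O(1/m)$. Now (3) gives $w=O(1/m)$.

**Step 2: the penalties.** Take expectations over the count $X$ seen by a light player $i$. We claim:

- **(P1)** If $\sigma\ge\Lambda^{1-2l}$, then $\mathbb E\Pi_l\le-K_0/2$.
- **(P2)** If $\sigma\le-\Lambda^{1-2l}$, then $\mathbb E\Pi_l\ge K_0/2$.
- **(P3)** If $|\sigma|\le\Lambda^{-1-2l}$, then $|\mathbb E\Pi_l|\le3\delta_0$.
- **(P4)** If $\sigma\ge-\Lambda^{-1-2l}$, then $\mathbb E\Pi_l\le3\delta_0$.

By independence,
$$\mathbb E\,\omega^X=g_i\prod_{\text{heavy }j}\frac{q_j-\beta}{1-\beta},\qquad g_i=\prod_{\text{light }j\ne i}\Big(1-\frac{p_j}{1-\beta}\Big).\tag{4}$$
Every factor has absolute value at most $1$. By Step 1, $g_i\ge1/2$ when $\sigma\le1/10$.

*Case A: $\sigma\le\kappa-\kappa^3/100$.* Each screen factor in (4) is at least $\kappa^3/200$, and $q_0-\beta=-\min(\sigma,\beta)\pm\varepsilon$.

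If every screen player had $q_j=\kappa$, then $\mathbb E\chi$ would be the probability that at most $r$ of the non-screen opponents play $a$. This probability is at least $1-1/r!\ge1-\delta_0^3$. The actual law of $X$ is within total variation distance $2r(|\sigma|+\varepsilon)$ of that ideal law. Hence
$$K_0|\mathbb E\chi-1|\le\Gamma(|\sigma|+\varepsilon)+\delta_0.\tag{5}$$
Therefore, for some $\xi\in[1/\Gamma,2]$,
$$\mathbb E\Pi_l=-\xi\Lambda^{2l}\min(\sigma,\beta)\pm(\Gamma|\sigma|+2\delta_0).$$
Since $\Lambda=\Gamma^3$ and $\Gamma\ge K_0$, this gives (P1)–(P3). For (P4), also use $\min(\sigma,\beta)\ge\beta\sigma$ for $0\le\sigma\le1$.

*Case B: $\sigma>\kappa-\kappa^3/100$.* Now every screen player has $q_j\le\kappa^3/64$. The event $X\le r$ requires at least $r$ of them to play $0$. So
$$|\mathbb E\chi|\le(8/\kappa^3)^r\,4^r(\kappa^3/64)^r=2^{-r}.$$
If $\sigma\le\kappa-2\beta$, then $g_i$ and the screen factors in (4) are positive, while the mirror factor is negative. Otherwise every screen factor has absolute value at most $2\beta$. In either case $\Lambda^{2l}\,\mathbb E\omega^X\le1$. Thus $\mathbb E\Pi_l\le-K_0/2$, which completes the proof of (P1)–(P4).

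**Step 3: $-\Lambda^{-5}<\sigma<\Lambda^{-3}$.**

For fillers, workers and anchors, the expected payoff without the penalty is $O(1/\delta_0)$, which is much less than $K_0$. If $\sigma\le-\Lambda^{-5}$, then by (P2) all fillers play $a$ with probability one. This contradicts Step 1.

It follows from (2) that $\sum q_j\le\mu/5$ over the heavy players. A reserve then gets at most $e^{\mu/5}-1-\mu<-\varepsilon$ from $a$, so no reserve plays $a$.

Suppose $\sigma\ge\Lambda^{-3}$. By (P1), no filler or worker plays $a$. If $\sigma\ge\Lambda^{-1}$, no anchor does either. Otherwise (P4) and (1) give $p_i\le\bar p_i+m^{-dm}+O(\delta_0)$ for every anchor. In both cases, including the bystanders,
$$w\le c-\mu+\mu/10+o(\mu).$$
But (3) gives $w\ge c-\mu/5$, a contradiction.

**Step 4: what the players see.** Step 3 holds for every $a$. So the heavy players are within $2\Lambda^{-3}$ of their nominal probabilities, and $w_a=c_a\pm\delta_0$. In particular, every filler, worker and anchor plays $0$ with positive probability. If such a player's expected payoff from $a$ is $U-p_{i,a}$, it follows that
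$$p_{i,a}=U_+\pm\varepsilon.\tag{6}$$

By (4)–(6), the fillers for $a$ satisfy $p_i=(Zg_i)_+\pm3\delta_0$, where $Z$ does not depend on $i$ and $g_i\in[1/2,1]$. There are $1/\delta_0$ of them, with total mass at most $1/4$. So each has mass $O(\delta_0)$.

Fillers and bystanders therefore have $\sum|p_j|^2=O(\delta_0)$. Their total probability on $a$ is $c_a-\sum_{j\in I\cup J}p_{j,a}\pm\delta_0$. Up to $O(\delta_0)$, their joint generating function is the Poisson one,
$$\exp\Big(\sum_ac_az_a-\sum_{j\in I\cup J}\langle p_j,z\rangle\Big).$$
This expression does not involve the bystanders' strategies. For $i\in I\cup J$, the count vector $X$ seen by $i$ thus satisfies
$$\mathbb E(1+z)^X=\Phi^*\Psi_i+O(4^{dr}\delta_0).$$

The functional $F\mapsto\ell_{i,a}(F/\Phi^*)$ has norm at most $m^{4Cm}$. Also $\Pr[|X|=j]\le1/\lceil j/2\rceil!$ for $j>m^2$, so the truncation in $h_{i,a}$ changes its expectation by at most $2^{-m^2}$. Hence
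$$\mathbb Eh_{i,a}(X)=\ell_{i,a}(\Psi_i)\pm\delta/2.$$

**Step 5: conclusion.** Apply (6) and (P3) with $l=1$. This gives the anchors' response in conclusion 1. By (1), their total probability on $a$ is $c_a-\mu\pm o(\mu)$. So the workers place at most $2\mu$ on each action, and both mass bounds follow. Equation (6) and (P4) with $l=2$ give the rest of conclusion 2.

If the workers have total mass at most $\mu/2$, then for every $a$ some filler must play $a$. By (P1) with $l=3$, this forces $\sigma_a<\Lambda^{-5}$. Now (P3) with $l=2$ gives conclusion 3. ∎

## 5. Storing the system in the moments

Take a system from Proposition 4. Index its functions and variables by
$$\mathcal A=\{\alpha\in\{0,\dots,m-1\}^d:|\alpha|\ge2\},\qquad|\mathcal A|=D.$$
Write $y[\alpha]\in\mathbb R^4$ for the coordinates of $y$ that $f_\alpha$ reads. We also regard $f_\alpha$ as a function on $\mathbb R^4$.

### 5.1 Construction

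Set
$$K=m^{12d},\quad B=K^{d+6},\quad\theta_2=m^{-4d},\quad\theta_1=\theta_2^{15},\quad\mu=\theta_1^{30},\quad\eta=\mu/B,$$
$$s=B^{-2dm},\qquad\varrho=s2^{-m}/K,$$
$$M_1=C_0m,\qquad M_2=200M_1,\qquad\lambda_g=\theta_g^{12M_g},\qquad\zeta=\theta_1^{M_1}.$$
The even constant $C_0\ge4d$ is fixed below.

Let $L_\alpha(x)=\prod_aL_{\alpha_a}(x_a)$, where
$$L_j(t)=\sum_i(-1)^{j+i}\binom ji\binom{j+i}{i}t^i$$
is the shifted Legendre polynomial. On $[0,1]^d$, the $L_\alpha$ are orthogonal and bounded by $1$ in absolute value, and $\int L_\alpha^2\ge(2m)^{-d}$.

**Workers.** A worker has a type $(\alpha,v,b)$, where
$$\alpha\in\mathcal A,\qquad v\in(\varrho/K)\mathbb Z^4\cap[-1,1]^4,\qquad b\in\{0,1/K,\dots,1-1/K\}^d.$$
The number of workers of this type is a nonnegative integer within $1$ of
$$K\big(1+f_\alpha(v/s)L_\alpha(b)\big).\tag{7}$$
There are $m^{O(m)}$ workers.

**Anchors.** There are two groups, $g=1,2$. Group $g$ has one anchor with home $\theta_gu$ for each $u\in\{1,\dots,2M_g\}^d$. Its homes have total mass $O(m^{d+1}\theta_g)$. Let $Q=\prod_{i\in I}\psi_{\bar p_i}$.

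**The stored vector.** Put $c_\alpha=(|\alpha|-1)!/\alpha!$, so that
$$\log\psi_p=\sum_{|\alpha|\ge2}(-1)^{|\alpha|-1}c_\alpha p^\alpha z^\alpha,\qquad 1/|\alpha|\le c_\alpha\le d^{|\alpha|}.$$
Fix a rational $\varpi=\pi^2\pm1/K$. Define reference moments and a reference series by
$$S^0_\alpha=\frac{\varpi DK^{d+5}}{(|\alpha|+1)(|\alpha|+2)}\int_{[0,1]^d}b^\alpha\,db,\qquad G^0=\exp\sum_{\alpha\in\mathcal A}(-1)^{|\alpha|-1}c_\alpha\eta^{|\alpha|}S^0_\alpha z^\alpha.$$
For a series $F$ and $\alpha\in\mathcal A$, let
$$y_\alpha(F)=(-1)^{|\alpha|-1}\mu^{-|\alpha|}\Big(\frac{F}{QG^0}\Big)_\alpha.$$
We will show that $y(\Psi)/s$ solves the system.

Let $V(F)$ be the polynomial of degree less than $m$ in each variable that equals $y_\alpha(F)$ at $\alpha/m$ for $\alpha\in\mathcal A$, and vanishes at $\alpha/m$ for $|\alpha|\le1$. Since $\|1/(QG^0)\|\le2$, Lagrange interpolation shows that the linear map $F\mapsto V(F)$ has norm $m^{O(m)}$, with an exponent independent of $C_0$. Choose $C_0$ so that this norm is at most $m^{M_1}$ and
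$$\zeta\le\mu\varrho^2,\qquad\zeta\le s\mu^{dm}/100.\tag{8}$$

**The anchors' functionals.** Fix a group and drop the index $g$. For a polynomial $V$ of degree at most $dm$, there are numbers $\tau_u(V)$, linear in $V$, such that
$$z_1\sum_u\tau_u(V)\Big(\frac1{1+\theta\langle u,z\rangle}-1\Big)=z_1^MV\quad\text{up to degree }2M,\tag{9}$$
and $\sum_u|\tau_u(V)|\le\theta^{-3M}\|V\|$.

Indeed, it suffices to solve
$$\sum_u\tau_uu^\alpha=(-\theta)^{-|\alpha|}\frac{\alpha!}{|\alpha|!}\,(z_1^{M-1}V)_\alpha,\qquad\alpha\in\{0,\dots,2M-1\}^d.$$
The right side has $\ell_1$-norm at most $\theta^{-2M}\|V\|$. The inverse of this Vandermonde system consists of coefficients of Lagrange polynomials, each at most $((2M+1)!)^d$ in absolute value. Finally, $(2M)^d((2M+1)!)^d\le\theta^{-M}$.

The anchor $i$ with home $\theta u$ receives
$$\ell_{i,1}(F)=\lambda\,\tau_u\Big(V\big((1+\langle\bar p_i,z\rangle)F\big)\Big),\qquad\ell_{i,a}=0\quad(a>1).$$
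These functionals have degree at most $dm$ and norm at most $2\theta^{8M}\le m^{-4dm}$.

**The workers' functionals.** For $t\in[-1,1]$ and $\beta\in\mathcal A$, define
$$\mathcal D_g^tF=\sum_{|\alpha|<M_g}\big(\lambda_g^{-1}F_{\alpha+M_ge_1}-tF_\alpha\big)z^\alpha,\qquad R_{\beta,t}(F)=\big(\mathcal D_1^t\mathcal D_2^t(F/Q)\big)(\beta/m).$$
Suppose $f_\alpha$ reads coordinates $\beta_1,\dots,\beta_4$. A worker of type $(\alpha,v,b)$ receives
$$\ell_{i,a}(F)=\eta b_a\Big(F(0)-\varrho^{-2}\sum_{j=1}^4R_{\beta_j,v_j}(F)\Big).$$
This has degree $O(m)$ and norm $m^{O(m)}$.

Choose $C$ so large that Proposition 5 applies, that $\delta\le\theta_g^{20M_g}$ for both $g$, and that $\delta|J|\le\eta\mu$. Fix any strategies satisfying its conclusions. Write $y=y(\Psi)$ and $V=V(\Psi)$.

### 5.2 The workers read the stored vector

**Lemma 6.** For every worker $i$,
$$R_{\beta,t}(\Psi_i)=(y_\beta-t)^2(1+O(\mu))+O(\zeta).$$

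*Proof.* Let $A_g=\prod\psi_{p_j}/\psi_{\bar p_j}$, taken over anchor group $g$. Let $G=\prod_{j\in J}\psi_{p_j}$ and $G_i=G/(1+\langle p_i,z\rangle)$. Then $\Psi_i/Q=A_2A_1G_i$.

Fix a group and drop $g$. Lemma 3 gives $\|\Psi\|,\|\Psi_j\|\le2$, so each anchor $j$ is within $O(\theta^{8M})$ of its home. Therefore $(1+\langle\bar p_j,z\rangle)\Psi_j=\Psi+O(\theta^{8M})$. Substituting this into the anchor's response gives
$$p_j=\bar p_j+\lambda\tau_u(V)e_1+O(\theta^{16M}).$$
Expand $A$ to first order in these displacements and use (9). We obtain $\|A-1\|\le\theta^{7M}$ and, up to degree $2M$,
$$A=1+\lambda z_1^MV+E,\qquad\|E\|\le\lambda\theta^{2M}.$$

For any series $F$ and $|\alpha|<M$, it follows that
$$(AF)_{\alpha+Me_1}=F_{\alpha+Me_1}+\lambda(VF)_\alpha+(EF)_{\alpha+Me_1},\qquad(AF)_\alpha=F_\alpha+(EF)_\alpha.$$
Consequently, if $\|F\|\le\theta^{-M}$ and $\|F_{\ge M}\|\le\theta^{13M}$, then
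$$\mathcal D^t(AF)=\big((V-t)F\big)_{<M}+O(\theta^M).\tag{10}$$

We apply (10) twice. The factors of $A_1G_i$ have total mass $O(\theta_2^{14})$. By Lemma 3 with $\rho=\theta_2^{-13}$, equation (10) applies to group 2 with $F=A_1G_i$. It gives
$$\mathcal D_2^t(\Psi_i/Q)=\big(A_1(V-t)G_i\big)_{<M_2}+O(\theta_2^{M_2}).$$
The operator $\mathcal D_1^t$ uses only degrees below $2M_1$ and has norm at most $2/\lambda_1$. So it turns this error into $O(\zeta)$.

The factors of $G_i$ have total mass $O(\mu)$. Lemma 3 with $\rho=\theta_1^{-28}$ gives $\|(G_i)_{\ge M_1/2}\|\le\theta_1^{14M_1}$. Also $\deg V\le M_1/4$ and $\|V-t\|\le3m^{M_1}$. So (10) applies to group 1 with $F=(V-t)G_i$, and removing the final truncation costs only $O(\zeta)$. Thus
$$\mathcal D_1^t\mathcal D_2^t(\Psi_i/Q)=(V-t)^2G_i+O(\zeta).$$
Evaluate at $\beta/m\in[0,1]^d$, where $V=y_\beta$ and $G_i=1+O(\mu)$. ∎

For a worker $i$ of type $(\alpha,v,b)$, put $u_i=(v-y[\alpha])/\varrho$. By Lemma 6 and (8),
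$$T_{i,a}=\eta b_a\big(1-|u_i|_2^2(1+O(\mu))+O(\mu)\big).$$
Call the worker *near* if $|u_i|_2\le2$. There are $O(DK^{d+5})$ near workers, and all other workers have $T_{i,a}\le0$. By conclusion 2, the workers' total mass is $O(\eta DK^{d+5})\le\mu/2$. So conclusion 3 applies.

Put $x_i=p_i/\eta$. Then $x_i\in[0,1]^d$, and
$$x_i=b\,(1-|u_i|_2^2)_++O(\mu)\quad\text{for near workers},\qquad\sum_{i\text{ not near}}|x_i|=O(\mu).\tag{11}$$

### 5.3 The stored vector is a solution

For $\alpha\in\mathcal A$, define
$$\Delta_\alpha=\sum_{i\in J}x_i^\alpha-S^0_\alpha,\qquad Y_\alpha=c_\alpha B^{-|\alpha|}\Delta_\alpha,\qquad Y^*=\max_\alpha|Y_\alpha|.$$

**Lemma 7.** For all $\alpha\in\mathcal A$, we have $|y_\alpha-Y_\alpha|\le(Y^*+s)/4$ and $|y_\alpha|\le1/2$.

*Proof.* Work modulo $z_1^m,\dots,z_d^m$. Then $(G/G^0)(z/\mu)=e^Z$, where $Z=\sum_\alpha(-1)^{|\alpha|-1}Y_\alpha z^\alpha$. By (11), $\Delta_\alpha=O(DK^{d+5})$. Since $|\alpha|\ge2$, this gives $\|Z\|\le1/B$. Hence
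$$\|e^Z-1-Z\|\le\|Z\|^2\le DY^*/B\le Y^*/4.$$
Now $\Psi/(QG^0)=A_1A_2G/G^0$ and $\|A_1A_2-1\|\le\zeta$. By (8), the factor $A_1A_2$ changes each rescaled coefficient by at most $s/4$. This proves the first claim. The second follows because $Y^*\le1/B$. ∎

For $\gamma\in\mathcal A$, let $U_\gamma$ be $L_\gamma$ with its constant and linear terms removed. With $\mathcal E=\sum_ax_a\partial_a$, define the test polynomial
$$P_\gamma=(\mathcal E+1)(\mathcal E+2)U_\gamma=\sum_{\beta\in\mathcal A,\ \beta\le\gamma}t_{\gamma\beta}x^\beta,$$
where $\beta\le\gamma$ is meant coordinatewise.

**Lemma 8.** Uniformly in $\gamma\in\mathcal A$,
$$\sum_\beta t_{\gamma\beta}\Delta_\beta=\pi^2K^{d+5}\Big(\int L_\gamma^2\Big)\big(f_\gamma(y/s)+o(1)\big).\tag{12}$$

*Proof.* Markov's inequality says that $\sup|F'|\le2m^2\sup|F|$ on $[0,1]$ for polynomials of degree at most $m$. So on $[0,1]^d$ we have $U_\gamma=O(m^2)$ and $P_\gamma=O(m^6)$, and $P_\gamma$ is $O(m^8)$-Lipschitz. Also $P_\gamma(0)=0$.

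For $j\ge1$,
$$\int_{\mathbb R^4}(1-|u|_2^2)_+^j\,du=\frac{\pi^2}{(j+1)(j+2)}.$$
Applying this to each monomial gives
$$\int_{\mathbb R^4}P_\gamma\big(b(1-|u|_2^2)_+\big)\,du=\pi^2U_\gamma(b).$$

For a near type, $|f_\alpha(v/s)-f_\alpha(y/s)|\le2^m\cdot2\varrho/s=2/K$. By (7), its multiplicity is $K(1+f_\alpha(y/s)L_\alpha(b))+O(1)$. By Lemma 7, the cube $[-1,1]^4$ contains the ball of radius $2\varrho$ around $y[\alpha]$.

Using (11), the sum $\sum_iP_\gamma(x_i)$ is therefore a Riemann sum of mesh $1/K$ in $(u,b)$, with an $O(m^8)$-Lipschitz integrand of bounded support. Hence
$$K^{-d-5}\sum_iP_\gamma(x_i)=\pi^2\sum_{\alpha\in\mathcal A}\int\big(1+f_\alpha(y/s)L_\alpha\big)U_\gamma+O(Dm^8/K).$$
Each $L_\alpha$ with $\alpha\in\mathcal A$ is orthogonal to affine functions, so $\int L_\alpha U_\gamma=\int L_\alpha L_\gamma$. The main term is thus
$$\pi^2D\int U_\gamma+\pi^2f_\gamma(y/s)\int L_\gamma^2.$$
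By definition, $\sum_\beta t_{\gamma\beta}S^0_\beta=\varpi DK^{d+5}\int U_\gamma$. Subtract this, and note that $(2m)^dDm^8/K=o(1)$. ∎

**Lemma 9.** The point $y/s$ solves the system.

*Proof.* The left side of (12) equals
$$\sum_{\beta\le\gamma}\frac{t_{\gamma\beta}}{c_\beta}B^{|\beta|}Y_\beta,\tag{13}$$
and $t_{\gamma\gamma}>0$. The formula for $L_j$ gives $|t_{\gamma\beta}|\le m|t_{\gamma,\beta+e_a}|$ whenever $\beta+e_a\le\gamma$. Also $c_{\beta+e_a}\le dm\,c_\beta$. So each coefficient in (13) with $\beta\ne\gamma$ is, in absolute value, at most $dm^2/B$ times the coefficient of $Y_\gamma$. Together they amount to at most half of it.

Suppose $Y^*\ge2s$, and choose $\gamma$ with $|Y_\gamma|=Y^*$. Then (13) has the sign of $Y_\gamma$. By Lemma 7, $y_\gamma$ has that sign too, and $|y_\gamma|\ge s$. The boundary condition of the system gives $f_\gamma(y/s)=-\operatorname{sign}Y_\gamma$. This contradicts (12).

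Hence $Y^*<2s$. For every $\gamma$, the sum (13) is then at most $2^{O(m)}B^{dm}s\le1$ in absolute value. By (12), $f_\gamma(y/s)=o(1)$ for every $\gamma$. ∎

## 6. Proof of the main results

*Proof of Theorem 1.* Apply Proposition 4, then the construction of Section 5.1, then Proposition 5. The game has $k=d+1$ actions and $n=m^{C'm}$ players. So
$$\log n=O(m\log m)\le N^{1/k}(\log N)^{O(1)}.$$
Its tables have $\mathrm{poly}(n)$ rational entries, each computable in time $\mathrm{poly}(n)$.

Since $\mu=m^{-1800d}$ and $\log n\ge m$, the choice $c=1800k$ gives $1/(n\log^cn)\le\mu/(10n)$. Given an equilibrium of either kind, compute the strategies of Proposition 5. Then compute $y(\Psi)/s$ by arithmetic on truncated power series. By Lemma 9 and Proposition 4, this yields a solution of End-of-Line. ∎

*Proof of Corollary 2.* An algorithm with running time $\exp(\log^kn/(\log\log n)^A)$ would solve End-of-Line in time $\exp(N(\log N)^{O(1)-A})$, where the $O(1)$ does not depend on $A$. For large $A$ this contradicts ETH for PPAD. ∎

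Theorem 1 itself is unconditional, and much weaker hypotheses already exclude an FPTAS. An FPTAS for two actions would solve End-of-Line in time $2^{\tilde O(\sqrt N)}$. An FPTAS for every fixed $k$ would solve every PPAD problem in time $2^{O(N^\gamma)}$ for every $\gamma>0$.
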